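\documentclass[oneside]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{thm}{subsection}
\newcommand{\db}[1]{\mathbf{D}^b(#1)}
\newcommand{\dperf}[1]{\mathbf{D}^{\mathrm{perf}}(#1)}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Z}{\mathfrak{Z}}
\newcommand{\pp}{\mathbb{P}^1}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Categorical Good Reduction for Degenerations with Arbitrary Singularities}
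\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study projective degenerations over a complex curve with regular total space, in any dimension and with no restriction on the singularities of the central fibre.
We show that the derived category of the generic fibre embeds in a smooth and proper family of categories, compatibly with the total space, if and only if the structure sheaf of its diagonal extends to a perfect complex on the fibre square.
This happens exactly when the derived category of the total space is an admissible subcategory of a category with a deformation absorption in the sense of Kuznetsov--Shinder.
The only obstruction is therefore a single class in negative $K$-theory.
For semistable degenerations we further show that, up to base change, it suffices to test this class in homotopy $K$-theory.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

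When a family of smooth projective varieties acquires singularities, the derived categories of its fibres cease to be smooth and proper.
It is sometimes possible to fill in the family of categories even though the family of varieties cannot be filled in.
To make this precise, let $R$ be the local ring of a smooth complex curve at a closed point, with uniformiser $t$ and generic point $\eta$.
By a \emph{degeneration} we mean a connected regular scheme $\X$, flat and projective over $R$.
We write $X=\X_\eta$ for its generic fibre and $\X_0$ for its central fibre.

One approach is to discard the part of $\db{\X}$ responsible for the singularities.
A \emph{deformation absorption} in the sense of \cite{KS1} gives an $R$-linear semiorthogonal decomposition
\[
\db{\X}=\langle\sh A,\sh T\rangle
\]
with $\sh A_\eta=0$ and $\sh T$ smooth and proper over $R$.
The central fibre of $\sh T$ is then a smooth and proper limit of $\db X$.
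Kuznetsov and Shinder construct such decompositions for nodal degenerations of odd dimension under a global hypothesis, and use them in \cite{KS2} to connect different families of Fano threefolds.

Another approach is to enlarge the category.
Kuznetsov \cite{Kuz} does this for nodal degenerations of even dimension.
Alexeev and Kuznetsov \cite{AK} treat a curve degenerating to two smooth curves meeting at a point.
In their family $\db X$ appears together with an additional exceptional object, so it is natural to allow further components on the generic fibre.

Each of these constructions relies on an explicit understanding of one kind of singularity.
The same holds for the absorptions known on a single variety, such as those for cyclic quotient surface singularities \cite{KKS} and for cones \cite{KP}.
Varshney \cite{Var} found an absorption for a non-reduced curve and for a threefold with non-isolated singularities, and asked how the former behaves under smoothing.
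In the other direction, Kalck, Pavic and Shinder \cite{KPS} showed that $K_{-1}$ of a singular variety obstructs decompositions of Kawamata type.
We know of no earlier criterion, necessary and sufficient, which applies to arbitrary singularities.

\subsection{Results and structure}

We give such a criterion for the following notion.

\begin{defn}
A degeneration $\X$ has \emph{good categorical reduction} if there are a smooth and proper $R$-linear dg category $\sh T$ and an $R$-linear functor $\db\X\to\sh T$ such that $\db X\to\sh T_\eta$ is fully faithful.
\end{defn}

Put $\Z=\X\times_R\X$, with central fibre $\Z_0$.
The central fibre $\X_0$ may be reducible or non-reduced, and its singular locus may have any dimension.

\begin{thm}\label{thm:main}
For any degeneration $\X$ the following are equivalent.
\begin{enumerate}
\item $\X$ has good categorical reduction.
\item $\db\X$ is an admissible subcategory of a proper $R$-linear category $\langle\sh A,\sh T\rangle$, where $\sh A_\eta=0$ and $\sh T$ is smooth and proper over $R$.
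\item The sheaf $\sh O_{\Delta_X}$ on $X\times_\eta X$ extends to a perfect complex on $\Z$.
\item The image of $[\sh O_{\Delta_X}]$ under the boundary map $K_0(X\times_\eta X)\to K_{-1}(\Z\text{ on }\Z_0)$ is zero.
\end{enumerate}
In (2) we may take $\sh A$ to be glued from derived categories of smooth projective complex varieties.
\end{thm}

The substance is that (3) implies (2): one perfect complex suffices to build a smooth and proper family.
No description of the singularities and no exceptional objects on $\X$ are needed.
It follows that good categorical reduction depends only on the $K$-motive of $X$ (Corollary \ref{cor:motivic}).
It also follows that it depends only on a Zariski neighbourhood of the critical locus (Corollary \ref{cor:local}).

The group $K_0(\Z)$ sees infinitesimal information along the singular locus.
Our second theorem removes this, replacing $K_0$ by homotopy $K$-theory, which can be computed from resolutions.

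\begin{thm}[=\ref{thm:KH}]
Suppose that $\X_0$ is a reduced simple normal crossing divisor and that $[\sh O_{\Delta_X}]$ lifts to $KH_0(\Z)$.
Then $\X$ acquires good categorical reduction after a finite base change and a modification of the central fibre.
\end{thm}

We should say what is not proved.
Unlike the special constructions above, ours gives no small description of the complement of $\db X$ in $\sh T_\eta$.
We do not claim that $\sh T$ is a component of a smooth projective family.
Finally, our criterion is a condition on $K$-theory classes, and we do not deduce it from triviality of the monodromy on cohomology.

The proof runs as follows.
In Section \ref{sec:H} we construct an auxiliary smooth and proper graded category $\sh H$, which does not depend on $\X$.
Twisting it by an autoequivalence $F$ detects the $F$-invariant part of $K$-theory.
In Section \ref{sec:proof} we use the perfect complex in (3) to build an autoequivalence which fixes the class of the generic fibre, but which has no invariants once perfect kernels are ignored.
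The singularities of the twisted category are then those of a category with zero $K$-theory, and this can be split off.
Section \ref{sec:conseq} contains the corollaries and the second theorem.

Several ideas are borrowed.
The use of Thomason's theorem to turn identities in $K_0$ into embeddings, and of Mather's mapping torus trick, follows Efimov's work on the Wall finiteness obstruction \cite{EfW}.
In Section \ref{sec:crepant} we compactify one of Keller's deformed Calabi--Yau completions \cite{Kel}; compactifications by gluing go back to \cite{EfH}, and are applied to Calabi--Yau completions in \cite{HSW}.
Section \ref{sec:sum} is modelled on Gompf's symplectic sum.
We also use Krah's phantom \cite{Kra}.

\subsubsection*{Notation and Conventions}
\begin{enumerate}
\item A \emph{category} is a small idempotent complete pretriangulated dg category, linear over $\mathsf O=\dperf\C$, $\dperf R$ or $\Gr$. Here $\Gr$ is the category of perfect complexes of $\mathbb Z$-graded vector spaces, and $\Gr$-linear categories are called \emph{graded}.
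\item Functors, tensor products and fibre products are derived, $\Hom$ denotes the mapping complex, and $K$-theory is nonconnective.
\item We put $\Lambda=K_0(\Gr)=\mathbb Z[q^{\pm1}]$ and $\theta=1-q$. A bar denotes the involution $q\mapsto q^{-1}$. A complex category is regarded as graded by tensoring with $\Gr$.
\end{enumerate}

\section{Preliminaries}

\subsection{Kernels and saturated categories}

A \emph{kernel} from $\sh C$ to $\sh D$ is a bimodule, or equivalently a colimit-preserving linear functor between the categories of modules.
It is \emph{perfect} if it lies in $\sh C^\op\otimes\sh D$, the thick subcategory generated by the kernels $\Hom(c,-)\otimes d$.
Every functor $f$ has a right adjoint kernel $f^R$.
If $V$ is perfect and $f,g$ are functors, then $fVg^R$ is perfect.

A category is \emph{smooth} if $\Id$ is perfect, and then every functor out of it is perfect.
It is \emph{proper} if it has a generator and its mapping complexes lie in $\mathsf O$.
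A composition of perfect kernels through a proper category is perfect.

We call a proper category \emph{saturated} if all functors $\sh C\to\mathsf O$ and $\sh C^\op\to\mathsf O$ are representable.
Saturated categories have Serre functors $\Se$.
Functors between them have both adjoints, related by $f^R=\Se f^L\Se^{-1}$.
Among these functors the perfect ones form a two-sided ideal closed under adjoints.

Smooth and proper categories are saturated, and are dualisable with dual $\sh C^\op$ \cite{TV}.
If $Y$ is regular and projective over $R$, not necessarily flat, then $\db Y$ is saturated.
For two such schemes we have $\Fun(\db Y,\db{Y'})=\db{Y\times_RY'}$, and the perfect kernels are the perfect complexes \cite{BNP}.

By a \emph{phantom} we mean a smooth and proper category with $[\Id]=0$ in $K_0(\sh C^\op\otimes\sh C)$.
Krah \cite{Kra} found a nonzero admissible subcategory $\Pi$ with $K_0(\Pi)=0$ in a complex category $\sh E$ with a full exceptional collection.
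It is a phantom, since $K_0(\Pi^\op\otimes\Pi)$ is a summand of $K_0(\Pi^\op\otimes\sh E)=0$.

\subsection{Localisations}

A \emph{localisation} is a Verdier quotient followed by idempotent completion.
Localisations are preserved by tensor products, and they preserve smoothness.
A \emph{localising invariant}, such as $K(\sh C\otimes-)$, is a functor to spectra taking them to fibre sequences.
Such an invariant is additive, so it vanishes on phantoms.

A triangulated subcategory of $\sh C$ is \emph{dense} if every object is a summand of one of its objects.

\begin{thm}[{\cite[Theorem 2.1]{Tho}}]\label{thm:thomason}
A dense strictly full triangulated subcategory contains every object whose class lies in the image of its Grothendieck group.
In particular, an object lifts along a localisation if and only if its class does, and $x\oplus x[1]$ always lifts.
\end{thm}

Suppose that $q_i:\sh C\to\sh C_i$, for $i=1,2$, are localisations with completely orthogonal kernels.
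Let $\rho_i:\sh C_i\to\sh C_{12}$ be the localisations onto the common quotient.
The idempotents $L_i=q_i^Rq_i$ commute, and there is a Mayer--Vietoris decomposition $\Id=L_1\times_{L_1L_2}L_2$.
Thus $\sh C=\sh C_1\times_{\sh C_{12}}\sh C_2$, and we call this a \emph{Zariski square}.
Conversely, the fibre product of any two localisations $\rho_i$ is a Zariski square, in which the $\ker\rho_i$ embed fully faithfully.
Localising invariants take Zariski squares to cartesian squares.

By Mayer--Vietoris, a module over $\sh C\otimes\sh D$ is perfect if and only if its two localisations are.
Applying this to both variables of $\Id$, and using $q_aq_b^R=\rho_a^R\rho_b$ for $a\neq b$, we find:
\begin{equation}\label{eq:zar}
\sh C\text{ is smooth}\iff\sh C_1,\sh C_2\text{ are smooth and }\rho_1^R\rho_2,\ \rho_2^R\rho_1\text{ are perfect.}
\end{equation}

\subsection{Gluing}

For a kernel $V$ from $\sh C$ to $\sh D$, let $[\sh C,\sh D]_V$ be the category generated by copies $\alpha(\sh C)$ and $\beta(\sh D)$ with
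\[
\Hom(\alpha c,\beta d)=0,\qquad\Hom(\beta d,\alpha c)=\Hom(d,Vc).
\]
Its modules are triples $(c,d,Vc\to d)$, with $\alpha c=(c,Vc)$ and $\beta d=(0,d)$.
We use the following standard facts; see \cite{EfH,LS}.
\begin{enumerate}
\item[(G1)] The gluing is smooth if and only if $\sh C,\sh D$ are smooth and $V$ is perfect. A gluing of saturated categories along a functor is saturated, and a gluing of phantoms along a functor is a phantom.
\item[(G2)] Localisations $r:\sh C\to\sh C'$ and $r':\sh D\to\sh D'$ induce a localisation $[\sh C,\sh D]_V\to[\sh C',\sh D']_{r'Vr^R}$, whose kernel is generated by $\alpha(\ker r)$ and $\beta(\ker r')$.
\item[(G3)] Let $V=\Cone(d:B\to\Id)$. Inverting the natural maps $\beta c\to\alpha c$ in $[\sh C,\sh C]_V$ gives the tensor algebra of $B[1]$ over $\sh C$, with differential $d$. Indeed, a module over either is a $\sh C$-module $c$ with a null-homotopy of $Bc\to c$.
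\item[(G4)] For an endofunctor $f$, inverting both natural maps $\beta c\to\alpha c\leftarrow\beta fc$ in $[\sh C,\sh C]_{\Id\oplus f}$ gives the \emph{mapping torus} of $f$, the coequaliser of $\Id$ and $f$.
\end{enumerate}
Taking $B$ to be a shift of $\Hom(G,-)\otimes G$ in (G3) freely adjoins an endomorphism of the object $G$ with prescribed differential.

\subsection{Making a functor fully faithful}

The next lemma will be used three times.

\begin{lemma}\label{lem:ff}
Let $\sh Q,\sh B,\sh E$ be saturated, and let $j:\sh Q\to\sh B$ be a functor.
Suppose that $C=\Cone(\Id\to j^Rj)$ lies in the triangulated subcategory generated by the functors which factor through $\sh E$.
Then there are
\begin{itemize}
\item a saturated category $\sh B'$, glued from $\sh B$ and finitely many copies of $\sh E$, with projection $p:\sh B'\to\sh B$, and
\item a fully faithful functor $j':\sh Q\to\sh B'$ with $pj'\cong j$.
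\end{itemize}
\end{lemma}
\begin{proof}
If functors $b_ia_i$ factor through $\sh E_i$, then the cone of a map $b_1a_1\to b_2a_2$ factors through the category of triples $(x_1,x_2,b_1x_1\to b_2x_2)$.
This category is $[\sh E_1,\sh E_2]_{b_2^Lb_1}$.
So $C=ba$ factors through a category $\sh E'$ glued from copies of $\sh E$.

Let $\sh B_1=[\sh B,\sh E']_{b^Lj^R}$ be the category of triples $(y,x,j^Ry\to bx)$, and define
\[
j_1(z)=(jz,\,az,\,j^Rjz\to Cz),\qquad r(y,x)=\fib(j^Ry\to bx).
\]
Then $rj_1\cong\Id$.
With $\ell=r^L$ this gives a map $\ell\to j_1$, and identifications $\Hom(\ell z,j_1z')=\Hom(z,z')$.
The projection $\sh B_1\to\sh B$ has right adjoint $y\mapsto(y,0)$, and $r(y,0)=j^Ry$.
So the projection takes $\ell\to j_1$ to the identity of $j$, and $c=\Cone(\ell\to j_1)$ is a functor $\sh Q\to\sh E'\subset\sh B_1$.

Define $\nu:\sh E'\to\sh B_1$ by $\nu x=j_1c^Lx\times_{cc^Lx}x$, and put $\sh B'=[\sh E',\sh B_1]_\nu$.
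The counit $c^Lc\to\Id$ gives a map $\nu cz\to j_1z$, and hence a functor $j'(z)=(cz,j_1z,\nu cz\to j_1z)$.
By the triangle identity there is a morphism of exact triangles
\[
(\ell c^Lcz\to\nu cz\to cz)\longrightarrow(\ell z\to j_1z\to cz)
\]
which is the identity on the last term.
Applying $\Hom(-,j_1z')$ gives
\[
\Hom(j_1z,j_1z')=\Hom(\nu cz,j_1z')\times_{\Hom(c^Lcz,z')}\Hom(z,z').
\]
Therefore
\begin{align*}
\Hom(j'z,j'z')&=\Hom(cz,cz')\times_{\Hom(\nu cz,j_1z')}\Hom(j_1z,j_1z')\\
&=\Hom(cz,cz')\times_{\Hom(c^Lcz,z')}\Hom(z,z').
\end{align*}
The map $\Hom(cz,cz')\to\Hom(c^Lcz,z')$ appearing here is the adjunction isomorphism.
So the projection to $\Hom(z,z')$ is an isomorphism, and it is left inverse to the map induced by $j'$.
\end{proof}

\section{A graded category detecting invariant classes}\label{sec:H}

\subsection{Statement}

An autoequivalence $F$ of a category $\sh C$ is the same as an action of $\Gr$, with $q$ acting by $F$.
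For a graded category $\sh H$ we write $\sh C\otimes_F\sh H$ for the tensor product over $\Gr$.

\begin{thm}\label{thm:H}
There are a smooth and proper graded category $\sh H$ and a graded functor $\lambda:\sh H\to\Gr$ such that the following hold for every pair $(\sh C,F)$.
\begin{enumerate}
\item If $1-F$ is invertible on $K_*(\sh C\otimes_\C\sh D)$ for every category $\sh D$, then $K_*(\sh C\otimes_F\sh H)=0$.
\item The image of $\lambda:K_0(\sh C\otimes_F\sh H)\to K_0(\sh C)$ contains every $F$-invariant class.
\end{enumerate}
\end{thm}

We will obtain $\sh H$ by gluing two unusual compactifications of the affine line.

\subsection{Compactifying the affine line}

\begin{lemma}\label{lem:line}
If $z$ has even degree $m$, then $\dperf{\C[z]}$ is a localisation of a phantom.
\end{lemma}
\begin{proof}
Let $\mathfrak P$ be the class of localisations of complex phantoms.
If $\sh D\in\mathfrak P$ then $[\Id]=0$, so every functor out of $\sh D$ is a perfect kernel of class zero.
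If $V$ is a perfect kernel of class zero from $\sh D$ to itself, then it lifts to the phantom by Theorem \ref{thm:thomason}.
So $[\sh D,\sh D]_V\in\mathfrak P$ by (G1) and (G2).
By (G3) and (G4), $\mathfrak P$ is closed under mapping tori, and under adjoining a perfect bimodule $B[1]$ with $[B]=0$.

Choose a nonzero object $G\in\Pi$, which has class zero.
Adjoin an endomorphism $e$ of $G$ of degree $0$, and then an endomorphism with differential $e^2-e$.
This gives $\sh D\in\mathfrak P$.
The functor $\Hom(G,-)$ extends to $\varepsilon:\sh D\to\dperf\C$, by sending $e$ to a projector of rank one in degree zero and the second generator to zero.
The image of $e$ defines a functor $\iota:\dperf\C\to\sh D$ with $\varepsilon\iota\cong\Id$.

The mapping tori of $\iota\varepsilon$ and $\varepsilon\iota$ agree, since both are the colimit of the cyclic diagram formed by $\iota$ and $\varepsilon$.
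Hence $\dperf{\C[x^{\pm1}]}\in\mathfrak P$.
Now adjoin simultaneously a generator with differential $x-1$ and a closed generator $z$.
Their degrees have opposite parity, so the corresponding bimodule has class zero.
Adjoining the first generator is the pushout along $\C[x]\to\C$, $x\mapsto1$, and gives $\C$.
Adjoining both gives $\C[z]$.
\end{proof}

Fix $\Theta\in\Gr$ of class $\theta$.

\begin{lemma}\label{lem:theta}
Let $\deg z=0$.
There are a smooth and proper graded category, glued from $\db\pp$ and a phantom, and a localisation of it onto $\dperf{\C[z]}$ which is given on $\db\pp$ by $x\mapsto\Theta\otimes x|_{\mathbb A^1}$.
\end{lemma}
\begin{proof}
Write $\sh V=\dperf{\C[z]}$, and let $\Pi'\to\sh V$ be as in Lemma \ref{lem:line}.
The perfect kernel $\Theta\otimes\Id_{\sh V}$ has class zero, so it lifts to a perfect kernel from $\db\pp$ to $\Pi'$.
By (G2) the gluing along this lift localises onto $[\sh V,\sh V]_{\Theta\otimes\Id}$.
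Compose with the localisation $(c,d)\mapsto d$, which sends $\alpha c$ to $\Theta\otimes c$.
\end{proof}

\subsection{Crepant compactifications}\label{sec:crepant}

Let $r_0:\overline{\sh V}\to\dperf{\C[z]}$ be a localisation of a smooth and proper graded category, with $\deg z=m$ even and kernel $\sh N$.
We construct another compactification of a line, in which the origin is orthogonal to the kernel on both sides.

The inverse Serre functor of $\overline{\sh V}$ is the bimodule dual of the diagonal, and this dual commutes with localisation.
So by the Koszul resolution, $B=\Se^{-1}[1-2m]$ satisfies $r_0Br_0^R\cong\Id[-m]$.
Multiplication by $z$ is then adjoint to a map $B\to r_0^Rr_0$.
The cone of $\Id\to r_0^Rr_0$ is a filtered colimit of objects of $\sh N^\op\otimes\sh N$, and $B$ is compact.
Hence there are maps
\begin{equation}\label{eq:Bprime}
B\longleftarrow B'\xrightarrow{\ d\ }\Id,
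\end{equation}
where the first has cone in $\sh N^\op\otimes\sh N$ and the second localises to multiplication by $z$.
We are free to add any object of $\sh N^\op\otimes\sh N$ to $B'$ as a direct summand, with zero maps.

Put $M=\Cone(d)$ and $\sh G=[\overline{\sh V},\overline{\sh V}]_M$, a smooth and proper category.
By (G2) and (G3), $\sh G$ localises onto the dg algebra generated by $z$ and $y$, with $zy=yz$, $\deg y=m-1$ and $dy=z$.
This algebra is quasi-isomorphic to its subalgebra $\C[y^2]$.
We obtain a localisation
\[
r:\sh G\to\dperf{\C[y^2]}.
\]
Its kernel $\sh L$ is generated by $\beta(\sh N)$ and the objects
\[
\kappa x=\Cone(\beta x\to\alpha x)=(x,B'x[1]),\qquad x\in\overline{\sh V}.
\]
Let $S=r^R(\C)$ be the image of the simple module.
It has finite-dimensional values, so it is an object of $\sh G$.
It generates a copy $\sh K$ of the category of torsion modules.

\begin{lemma}\label{lem:crepant}
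The subcategories $\sh K$ and $\sh L$ are completely orthogonal.
\end{lemma}
\begin{proof}
We have $\Hom(\sh L,S)=0$ by adjunction.
The object $S$ is a triple $(S_0,S_0,MS_0\to S_0)$, where $S_0=r_0^R(\C)$ and the structure map is a retraction of $S_0\to MS_0$.
Since $\Hom(\sh N,S_0)=0$, we have $B'S_0=BS_0$.
Serre duality then gives
\begin{equation}\label{eq:serre}
\Hom(B'S_0,\sh N)=0.
\end{equation}
The retraction splits $MS_0=S_0\oplus B'S_0[1]$, so for any triple $(x,x',Mx\to x')$ we have
\[
\Hom(S,(x,x'))=\fib\big(\Hom(S_0,x)\to\Hom(B'S_0[1],x')\big).
\]
On $\beta(\sh N)$ this vanishes by \eqref{eq:serre}.
On $\kappa x$ the map is the one induced by the functor $B'$.
The cone of $B'x\to Bx$ lies in $\sh N$, so by \eqref{eq:serre} this map is identified with
\[
B:\Hom(S_0,x)\to\Hom(BS_0,Bx).
\]
It is an isomorphism because $B$ is an equivalence.
\end{proof}

We apply this construction twice, using subscripts to distinguish the results.
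\begin{itemize}
\item Lemma \ref{lem:theta} gives $r_1:\sh G_1\to\mathbb A_1=\dperf{\C[v]}$, with $\deg v=-2$.
\item Lemma \ref{lem:line} with $m=2$ gives $r_2:\sh G_2\to\mathbb A_2=\dperf{\C[u]}$, with $\deg u=2$. Here $\sh G_2$ is a phantom.
\end{itemize}

We need to know the Euler form $\chi$ of $\sh G_1$, which is antilinear in the first variable.
Let $P\in\db\pp\subset\overline{\sh V}$ be the skyscraper sheaf at infinity, which lies in $\sh N$.
Then $K_0(\sh G_1)$ is free over $\Lambda$ on
\[
o=[\beta\sh O],\qquad e=-[\beta P],\qquad f=[\kappa\sh O],\qquad g=[\kappa P].
\]
The last three classes come from $\sh L_1$, while $r_1(\beta\sh O)=\Theta\otimes\C[v]$.

\begin{lemma}\label{lem:lattice}
We can choose $B'$ so that $[\sh O]\mapsto f$, $[P]\mapsto e$ defines an isometric embedding $K_0(\db\pp)\to K_0(\sh G_1)$.
Moreover $[S]=\bar\theta s$ for a class $s$ coming from $\sh L_1$, such that $o,e,f,s$ is a basis and
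\[
\chi(o,s)=1,\qquad\chi(e,s)=\chi(f,s)=0.
\]
\end{lemma}
\begin{proof}
We have $K_0(\overline{\sh V})=K_0(\db\pp)$, on which $B=\Se^{-1}[1]$ acts as $\sh O(2)$.
Since $r_0[\sh O]=\theta$ is not a torsion element, all classes from $\sh N$ are multiples of $[P]$.
So $[B'\sh O]-[\sh O(2)]$ is such a multiple, and we compute
\[
\chi(e,e)=0,\quad\chi(f,e)=1,\quad\chi(e,f)=\chi(P,B'\sh O)=-1,\quad\chi(f,f)=1+\chi(\sh O,B'\sh O).
\]
Adding $W\otimes\Hom(P,-)\otimes P$ to $B'$, for $W\in\Gr$, changes $\chi(\sh O,B'\sh O)$ by $-[W]$.
We may therefore arrange that $\chi(f,f)=1$, which proves the first claim.

By adjunction, $\chi(-,S)$ takes the values $\bar\theta,0,0,0$ on $o,e,f,g$.
The form is unimodular, so $[S]=\bar\theta s$, where $\chi(-,s)$ takes the values $1,0,0,0$.
We have $\chi(S,S)=0$ because $v$ has even degree, so $s$ has no $o$-component.
The form on $\langle e,f\rangle$ is unimodular, so its right orthogonal in $\langle e,f,g\rangle$ is a complement of rank one.
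It contains $s$, and $s$ generates it since $\chi(o,s)=1$.
\end{proof}

\subsection{Gluing the two compactifications}\label{sec:sum}

Set $uv=1$ and $\mathbb U=\dperf{\C[u^{\pm1}]}$, with localisations $a_i:\mathbb A_i\to\mathbb U$.
Let $\sh D_i$ be the localisation of $\sh G_i$ by $\sh K_i$, and let $\rho_i:\sh D_i\to\mathbb U$ be the induced localisation.
By Lemma \ref{lem:crepant} we have Zariski squares $\sh G_i=\sh D_i\times_{\mathbb U}\mathbb A_i$.
We form two more:
\[
\sh Kr=\mathbb A_1\times_{\mathbb U}\mathbb A_2,\qquad\sh H'=\sh D_1\times_{\mathbb U}\sh D_2.
\]
The first is a projective line whose coordinate has degree $2$.
It is the graded Kronecker category of \cite{KS1}, generated by an exceptional pair.

\begin{prop}
The graded category $\sh H'$ is smooth and proper.
\end{prop}
\begin{proof}
We first bound the mapping complexes.
By passing to summands, it suffices to consider objects whose components come from $\sh G_1$ and $\sh G_2$.
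In the following paragraph each category stands for the mapping complex between the images of two such objects.

The complex $\mathbb A_1$ is bounded above, and $\fib(\mathbb A_1\to\mathbb U)$ is bounded below.
Since $\sh G_1$ is proper, its Zariski square shows that $\sh D_1$ is bounded below and that $\fib(\sh D_1\to\mathbb U)=\fib(\sh G_1\to\mathbb A_1)$ is bounded above.
Symmetrically, $\sh D_2$ is bounded above and $\fib(\sh D_2\to\mathbb U)$ is bounded below.
Now $\sh H'$ is an extension of $\sh D_1$ by $\fib(\sh D_2\to\mathbb U)$, and also of $\sh D_2$ by $\fib(\sh D_1\to\mathbb U)$.
So it is bounded on both sides.
All these complexes are finite-dimensional in each degree.

For smoothness, by \eqref{eq:zar} and symmetry it suffices to show that $\rho_2^R\rho_1$ is perfect.
Applying \eqref{eq:zar} to $\sh G_1$ and $\sh G_2$ shows that $a_1^R\rho_1$ and $\rho_2^Ra_2$ are perfect.
Write $\tilde V=V\oplus V[1]$, and let $p_i:\sh Kr\to\mathbb A_i$ be the projections.
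By Theorem \ref{thm:thomason} there are perfect kernels $V_1$ from $\sh D_1$ to $\sh Kr$, and $V_2$ from $\sh Kr$ to $\sh D_2$, with
\[
p_1V_1=a_1^R\tilde\rho_1,\qquad V_2p_2^R=\widetilde{\rho_2^R}\,a_2.
\]
The first identity says that $p_1V_1$ is already local for $a_1$, so Mayer--Vietoris gives $V_1=p_2^Rp_2V_1$.
Hence
\[
V_2V_1=\widetilde{\rho_2^R}\,a_2p_2V_1=\widetilde{\rho_2^R}\,a_1p_1V_1=\widetilde{\rho_2^R}\,\tilde\rho_1.
\]
The left side is perfect since $\sh Kr$ is proper, and the right side has $\rho_2^R\rho_1$ as a summand.
Finally, a smooth category has a generator.
\end{proof}

Recall that $\sh L_1$ embeds fully faithfully in both $\sh G_1$ and $\sh H'$.
Choose a functor $j:\db\pp\to\sh L_1\subset\sh H'$ sending $[\sh O]$ and $[P]$ to the classes $f$ and $e$ of $\sh G_1$.
It is an isometry, so $\Cone(\Id\to j^Rj)$ has class zero.
The endofunctors factoring through $\Pi$ generate a dense subcategory, because $\C$ is a summand of $\Hom(G,G)$.
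By Theorem \ref{thm:thomason}, Lemma \ref{lem:ff} applies with $\sh E=\Pi$.
It embeds $\db\pp$ in a smooth and proper category glued from $\sh H'$ and phantoms.

We define $\sh H$ to be the orthogonal complement of this copy of $\db\pp$.
For every localising invariant $E$ we then have
\begin{equation}\label{eq:EH}
E(\sh H')=E(\db\pp)\oplus E(\sh H),
\end{equation}
where the first summand is embedded by $j$.

\subsection{The $K$-theory of $\sh H$}

\begin{lemma}\label{lem:E}
Let $E$ be a localising invariant of graded categories on which $\theta$ is invertible.
If $E(\Gr)\to E(\mathbb A_2)$ is an equivalence, then $E(\sh H)=0$.
\end{lemma}
\begin{proof}
The category $\sh K_1$ is the kernel of $\sh Kr\to\mathbb A_2$.
The structure sheaf and the simple torsion module give $E(\sh Kr)=E(\Gr)^{\oplus2}$.
So the hypothesis implies that $S$ induces an equivalence $E(\Gr)\simeq E(\sh K_1)$.
By Lemma \ref{lem:lattice}, $E(\sh D_1)$ is then the sum of three copies of $E(\Gr)$, indexed by $o,e,f$.

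The summand indexed by $o$ maps to $E(\mathbb U)$ by $\theta$ times the map $E(\mathbb A_2)\to E(\mathbb U)$.
The cofibre of this map is $\Sigma E(\sh K_2)$.
As $\sh G_2$ is a phantom, $E(\sh D_2)$ maps isomorphically onto this cofibre.
So the summand indexed by $o$ and $E(\sh D_2)$ together map isomorphically onto $E(\mathbb U)$.

Therefore $E(\sh H')=E(\sh D_1)\times_{E(\mathbb U)}E(\sh D_2)$ is identified with the summands indexed by $e$ and $f$.
In other words $E(j)$ is an equivalence, and we conclude by \eqref{eq:EH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H}]
(1) Perfect modules over a polynomial algebra on generators of degree $2$ have a bounded t-structure whose heart is the category of finite-dimensional vector spaces.
By the theorem of the heart \cite{Bar,AGH}, such an algebra has the $K$-theory of $\C$, and likewise in the graded setting.
So Lemma \ref{lem:E} applies to $K(-)[\theta^{-1}]$ and to $K(\mathbb A_2\otimes-)[\theta^{-1}]$.

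Passing to opposite categories, we find that $K(\sh H^\op\otimes_\Gr-)[\theta^{-1}]$ vanishes on both $\Gr$ and $\mathbb A_2$.
The lemma applies to this invariant too.
Thus $\theta^N[\Id_{\sh H}]=0$ in $K_0(\sh H^\op\otimes_\Gr\sh H)$ for some $N$, and $\theta$ is nilpotent on $E_*(\sh H)$ for every $E$.

Now take $E=K(\sh C\otimes_F-)$.
By hypothesis, $\theta$ is invertible on $E_*$ of any category induced from a complex category, such as $\Gr$, $\sh K_i$ and $\mathbb U$.
By the five lemma it is invertible on $E_*$ of $\sh G_i$, $\sh D_i$, $\sh H'$ and $\sh H$.
Being also nilpotent, it forces $E_*(\sh H)=0$.

(2) Choose $\ell\in\sh L_1$ of class $s$, and let $\lambda$ be the functor $\Hom(-,\ell)^\vee$.
This makes sense on both $\sh G_1$ and $\sh H'$, compatibly on $\sh L_1$.
We also write $\lambda$ for its composition with the projection $\sh H\to\sh H'$.

Let $c\in K_0(\sh C)$ be invariant.
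The class $c\otimes o\in K_0(\sh C\otimes_F\sh G_1)$ maps to $(1-F)c\otimes[\C[v]]=0$ under $r_1$.
So it comes from a class $\sigma\in K_0(\sh C\otimes_F\sh L_1)$, and $\lambda(\sigma)=c$ since $\chi(o,s)=1$.
Decompose the image of $\sigma$ using \eqref{eq:EH}.
The functor $\lambda j$ has class zero, as $\chi(e,s)=\chi(f,s)=0$.
So the component of $\sigma$ in $K_0(\sh C\otimes_F\sh H)$ also maps to $c$.
\end{proof}

\section{The criterion for good categorical reduction}\label{sec:proof}

\subsection{The ring of kernels}

Let $\sh P=\db\X$, let $n$ be the relative dimension, and let $\omega$ be the relative dualising line bundle.
The group $G_0(\Z)=K_0(\Fun(\sh P,\sh P))$ is a ring under composition.
It has two ideals: the image $I$ of $K_0(\Z)$, and the image $J$ of $G_0(\Z_0)$.
The second is the kernel of restriction to the generic fibre.
Condition (4) of Theorem \ref{thm:main} says precisely that $1\in I+J$.

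\begin{lemma}\label{lem:idem}
If $1\in I+J$, then there is an idempotent $\pi\in I$ with $1-\pi\in J$.
\end{lemma}
\begin{proof}
Let $i:\Z_0\to\Z$ be the inclusion.
For perfect kernels $\Phi,\Phi'$ and $y\in\db{\Z_0}$ we have
\[
\Phi\circ i_*y\circ\Phi'=i_*(i^*\Phi\circ y\circ i^*\Phi').
\]
The complex in brackets is perfect on $\Z_0$, as one checks on external products.
For perfect complexes $y,y'$ on $\Z_0$ we have $i_*y\circ i_*y'=i_*(y\circ i^*i_*y')$.
This has class zero, because $\Z_0$ is a principal divisor.
Hence $(IJI)^2=0$.

Choose $\phi\in I$ with $1-\phi\in J$.
Then $\phi-\phi^2\in I\cap J$, so $(\phi-\phi^2)^6=0$.
Lifting idempotents in $\mathbb Z[\phi]$ gives an idempotent $\pi$ congruent to $\phi$ modulo $\phi-\phi^2$.
\end{proof}

The rest of the work is contained in the following statement.

\begin{prop}\label{prop:factor}
Every idempotent $\pi\in I$ is the class of a functor $\sh P\to\sh P$ which factors through a smooth and proper $R$-linear category.
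\end{prop}

We prove it in the next two subsections.

\subsection{An autoequivalence}

Taking adjoints defines additive maps $x\mapsto x^L,x^R$ on $G_0(\Z)$, which reverse products and preserve $I$.
Put
\[
w=1-\omega^{-1}+(1-\pi)^L\omega^{-1}(1-\pi).
\]
Then $w-1\in I$, and $w^R=1-\omega+(1-\pi)^R\omega(1-\pi)$.
As $\pi$ is idempotent,
\begin{equation}\label{eq:w}
w\pi=(1-\omega^{-1})\pi,\qquad w^R\pi=(1-\omega)\pi.
\end{equation}
Choose a perfect kernel $\Psi$ of class $w-1$, put $W=\Id\oplus\Psi$, and consider the saturated categories
\[
\sh W=[\sh P,\sh P]_W,\qquad\sh W_0=[\sh P,\sh P]_{\Id}.
\]
Let $F$ and $F_0$ be their Serre functors shifted by $[-n]$.

Comparing the functors they represent, we see that the Serre functor of $\sh W$ sends $\alpha x$ to $(\Se x,0)$ and $\beta y$ to $(W^R\Se y,\Se y)$.
Also $(x,y)$ has the class of $\alpha x+\beta(y-Wx)$.
So $F$ acts on $K_0(\Fun(\sh P,\sh W))=G_0(\Z)^{\oplus2}$ by
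\[
F(x,y)=\big(\omega x+w^R\omega(y-wx),\ \omega(y-wx)\big).
\]
By \eqref{eq:w}, \emph{the class $(\pi,\pi)$ is $F$-invariant.}

Setting $w=1$ shows that $F_0$ has class $\omega A$ in $K_0(\Fun(\sh W_0,\sh W_0))=M_2(G_0(\Z))$, where
\[
A=\begin{pmatrix}0&1\\-1&1\end{pmatrix}.
\]
We have $\det(1-A)=1$, and $\omega-1$ is nilpotent in $K_0(\X)$.
So \emph{$1-F_0$ is invertible in this ring.}

Now form the twisted categories
\[
\sh B=\sh W\otimes_F\sh H,\qquad\sh Q=\sh W_0\otimes_{F_0}\sh H.
\]
Since $\sh H$ is dualisable, for every $R$-linear category $\sh X$ we have
\begin{equation}\label{eq:fun}
\Fun(\sh X,\sh B)=\Fun(\sh X,\sh W)\otimes_F\sh H,
\end{equation}
and similarly for $\sh Q$.
The same duality gives $\Fun(\sh B,\dperf R)=\sh W^\op\otimes_\Gr\sh H^\op=\sh B^\op$, and likewise for $\sh B^\op$.
So $\sh B$ and $\sh Q$ are saturated.
Theorem \ref{thm:H}(1) gives
\begin{equation}\label{eq:Q}
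K_*(\sh X\otimes\sh Q)=0,\qquad K_*(\Fun(\sh X,\sh Q))=0
\end{equation}
for every $\sh X$.
Theorem \ref{thm:H}(2), applied to $\Fun(\sh P,\sh W)$, gives a functor $\sigma:\sh P\to\sh B$ such that $\lambda\sigma$ has class $(\pi,\pi)$.
Composing $\lambda$ with the first projection gives $\rho:\sh B\to\sh P$ with
\begin{equation}\label{eq:factor}
[\rho\sigma]=\pi.
\end{equation}
It remains to replace $\sh B$ by a smooth category.

\subsection{Removing the singularities}

For saturated categories, let $\overline{\Fun}(\sh C,\sh D)$ be the localisation of $\Fun(\sh C,\sh D)$ by the perfect kernels.
These form a two-sided ideal, so composition descends.
We obtain an $(\infty,2)$-category with the same objects, whose zero objects are the smooth categories.
We refer to its equivalences as \emph{singular equivalences}.
A functor is a singular equivalence exactly when the unit and counit of its adjunction have perfect cones.

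\begin{lemma}\label{lem:singeq}
There is a functor $j:\sh Q\to\sh B$ which is a singular equivalence.
\end{lemma}
\begin{proof}
The forgetful functor $h:\sh W\to\sh W_0$ has left adjoint $(x,y)\mapsto(x,y\oplus\Psi x)$.
The cones of the unit and counit are shifts of $(x,y)\mapsto\beta\Psi x$, which is perfect.
So $h$ is a singular equivalence, and $h^L\cong h^R$ in $\overline{\Fun}$.
Since $h^R=Fh^LF_0^{-1}$, it follows that $hF\cong F_0h$ in $\overline{\Fun}$.

An action of $\mathbb Z$ is a single autoequivalence, so this isomorphism needs no further coherence.
It makes $h$ an equivalence of $\Gr$-modules $\overline{\Fun}(\sh X,\sh W)\simeq\overline{\Fun}(\sh X,\sh W_0)$, naturally in $\sh X$.
The identity \eqref{eq:fun} restricts to perfect kernels, and tensor products preserve localisations, so it also holds for $\overline{\Fun}$.
Hence $\overline{\Fun}(-,\sh B)\simeq\overline{\Fun}(-,\sh Q)$.
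By the Yoneda lemma there is an invertible object in $\overline{\Fun}(\sh Q,\sh B)$.

By Theorem \ref{thm:thomason}, the obstruction to lifting it to a functor lies in $K_{-1}(\sh Q^\op\otimes\sh B)=K_{-1}(\sh B^\op\otimes\sh Q)$.
This group vanishes by \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
The cone of $\Id\to j^Rj$ lies in $\sh Q^\op\otimes\sh Q$, which has $K_0=0$ by \eqref{eq:Q}.
By Theorem \ref{thm:thomason}, it lies in the triangulated subcategory generated by the kernels $\Hom(c,-)\otimes d$.
These factor through $\dperf R$.
So Lemma \ref{lem:ff} gives a fully faithful functor $j':\sh Q\to\sh B'$, where $\sh B'$ is glued from $\sh B$ and copies of $\dperf R$.
Write $\sh B'=\langle\sh T,j'\sh Q\rangle$.

The added components are smooth, so $p:\sh B'\to\sh B$ is a singular equivalence.
Since $pj'=j$, the functor $j'$ is one too.
Thus the projector $\Cone(j'j'^R\to\Id)$ onto $\sh T$ is perfect, which means that $\sh T$ is smooth.
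It is proper, being admissible in $\sh B'$.

Finally, regard $\sigma$ as a functor into $\sh B'$, so that $[\rho p\sigma]=\pi$ by \eqref{eq:factor}.
The component of $\sigma$ in $j'\sh Q$ has class zero by \eqref{eq:Q}.
Replacing $\sigma$ by its component in $\sh T$ gives the required factorisation.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Conditions (3) and (4) are equivalent by Theorem \ref{thm:thomason} and the localisation sequence of \cite{TT}.
Given (2), projecting onto $\sh T$ gives (1), since $\sh A_\eta=0$.
Given (1), let $f:\sh P\to\sh T$ be the functor.
Since $\Id_{\sh T}$ is perfect, so is $f^Rf$.
This is a perfect complex on $\Z$ whose generic fibre is $\sh O_{\Delta_X}$, which proves (3).

Now assume (3).
Pulling back along a resolution of the central fibre preserves (3), and embeds $\db\X$ as an admissible subcategory.
So we may assume that the reduced components $V_i$ of $\X_0$ are smooth.
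Let $\pi$ be given by Lemma \ref{lem:idem} and $\sh T_1$ by Proposition \ref{prop:factor}, and put
\[
\sh E=\sh T_1\times\dperf R\times\prod_i\db{V_i}.
\]
Let $\sh F\subset\db\Z$ be the triangulated subcategory generated by the functors which factor through $\sh E$.

Any coherent sheaf supported on $\Z_0$ is an iterated extension of sheaves on the varieties $V_i\times V_k$.
So $\sh F$ contains every complex supported on $\Z_0$.
It also contains the external products of perfect complexes.
The thick subcategory generated by these objects contains $\dperf\Z$, and its image is dense in $\db{X\times_\eta X}$.
It follows that $\sh F$ is dense in $\db\Z$.
Moreover both $\pi$ and $1-\pi\in J$ are classes from $\sh F$.
By Theorem \ref{thm:thomason}, $\Id_{\sh P}\in\sh F$.

Apply Lemma \ref{lem:ff} to the functor $\sh P\to0$.
It embeds $\sh P$ as an admissible subcategory of a saturated category glued from copies of $\sh T_1$, $\dperf R$ and the $\db{V_i}$.
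All these components are admissible, so we may mutate the copies of the $\db{V_i}$ to the left.
They generate a subcategory $\sh A$ with $\sh A_\eta=0$.
The remaining components generate a category $\sh T$ glued from smooth and proper categories along functors.
It is smooth and proper by (G1), which proves (2). \qed

\section{Consequences and base change}\label{sec:conseq}

\subsection{What the criterion depends on}

\begin{cor}\label{cor:motivic}
Let $\X$ and $\mathfrak Y$ be degenerations with generic fibres $X$ and $Y$.
Suppose that $[\sh O_{\Delta_X}]$ is the composition of two classes in $K_0(X\times_\eta Y)$ and $K_0(Y\times_\eta X)$.
If $\mathfrak Y$ has good categorical reduction, then so does $\X$.
In particular, the property does not depend on the regular model of $X$.
\end{cor}
\begin{proof}
Extend the two classes to bounded coherent complexes, that is, to functors $a:\db\X\to\db{\mathfrak Y}$ and $b:\db{\mathfrak Y}\to\db\X$.
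If $\Phi$ is a perfect extension of $\sh O_{\Delta_Y}$, then $b\Phi a$ is perfect and its class extends $[\sh O_{\Delta_X}]$.
\end{proof}

Let $C\subset\X_0$ be the locus where $\X$ is not smooth over $R$.

\begin{cor}\label{cor:local}
Suppose that an open neighbourhood of $C$ in $\X$ has an \'etale $R$-morphism to a degeneration $\mathfrak Y$, injective on the closed points of $C$.
If $\mathfrak Y$ has good categorical reduction, then so does $\X$.
\end{cor}
\begin{proof}
The scheme $\Z$ is regular outside $C\times C$.
By \cite{Orl}, its singularity category agrees with that of any open neighbourhood $U$ of $C\times C$.
The Grothendieck group of this category is $G_0(\Z)/I$, and $G_0(\Z_0)\to G_0(U_0)$ is surjective.
So the condition $1\in I+J$ holds as soon as $[\sh O_{\Delta_\X}]|_U$ is a sum of classes from $K_0(U)$ and $G_0(U_0)$.

The preimage of $\Delta_{\mathfrak Y}$ is the disjoint union of the diagonal and a closed subscheme, which misses $C\times C$ by injectivity.
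So for small $U$, the sheaf $\sh O_{\Delta_\X}|_U$ is the \'etale pullback of $\sh O_{\Delta_{\mathfrak Y}}$.
Pulling back the corresponding decomposition for $\mathfrak Y$ proves the claim.
\end{proof}

\subsection{Homotopy $K$-theory}

Call $\X$ \emph{semistable} if $\X_0$ is a reduced simple normal crossing divisor.

\begin{lemma}\label{lem:regular}
Let $\X$ be semistable of relative dimension $n$, let $m>(n+1)^2$, and let $R'=R[s]/(s^m-t)$.
There is a semistable modification $\X'$ of the central fibre of $\X\times_RR'$ such that the map $\Z'=\X'\times_{R'}\X'\to\Z$ factors, Zariski locally on $\Z'$, through a regular scheme.
\end{lemma}
\begin{proof}
Order the components of $\X_0$, so that locally $t=x_1\cdots x_a$ with $a\le n+1$.
Dilate each simplex of the dual complex by $m$, and cut it by the hyperplanes on which a sum of consecutive coordinates is an integer.
The corresponding toroidal modification $\X'$ is projective and semistable \cite[Chapter III]{KKMS}.
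Near any point of $\X'_0$ there are integers $0=k_0\le\dots\le k_{a-1}<m$ such that
\[
s^{k_i}\mid X_i\mid s^{k_i+1},\qquad\text{where }X_i=x_1\cdots x_i.
\]

Near a point of $\Z_0$ there is a regular morphism from $\Z$ to $T=\{x_1\cdots x_a=y_1\cdots y_b\}$.
Work in the local ring of $\Z'$ at a point above it, and define $Y_j$ and $l_j$ for the second factor in the same way.
Extend these sequences to all integer indices by $X_{i+a}=tX_i$ and $k_{i+a}=k_i+m$, and similarly for $Y_j$ and $l_j$.

As $m>ab$, there is an integer $c$ with $k_i+c\ne l_j$ for all $i,j$.
Then the elements $s^cX_i$ and $Y_j$ merge into a single chain, in which each term divides the next and a shift by $a+b$ multiplies by $t$.
Let $z_1,\dots,z_{a+b}$ be the successive quotients in one period.
The $x_i$ are the products over the blocks of one partition of the $z_k$, and the $y_j$ are the products over the blocks of another.
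So the map to $T$ factors through $\mathbb A^{a+b}$, and the map to $\Z$ factors through the regular scheme $\Z\times_T\mathbb A^{a+b}$.
On the generic fibre there is nothing to prove.
\end{proof}

\begin{thm}\label{thm:KH}
Suppose that $\X$ is semistable and that $[\sh O_{\Delta_X}]$ lifts to $KH_0(\Z)$.
Then $\X$ acquires good categorical reduction after a finite base change and a modification of the central fibre.
\end{thm}
\begin{proof}
The fibre $\mathsf N$ of $K\to KH$ satisfies Zariski descent and vanishes on regular schemes \cite{TT,Wei}.
So the map in Lemma \ref{lem:regular} induces zero on the homotopy sheaves of $\mathsf N$.
It therefore raises the filtration on $\pi_*\mathsf N$ given by the Zariski descent spectral sequence.
This filtration has at most $\dim\Z+1$ steps.

Applying the lemma $\dim\Z+1$ times, we obtain a semistable $\X'$ for which $\pi_*\mathsf N(\Z)\to\pi_*\mathsf N(\Z')$ is zero.
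The given class in $KH_0(\Z)$ then pulls back to a class which lifts to $K_0(\Z')$.
On the generic fibre $K=KH$, so this lift extends the class of the diagonal.
Now apply Theorem \ref{thm:main}.
\end{proof}

Since $KH$ satisfies descent for blow-ups \cite{Cis}, the hypothesis can be checked on smooth schemes.
We illustrate this in the simplest case of non-isolated singularities.

\begin{example}
Let $\X_0=V_1\cup V_2$ be semistable, with double locus $D$.
Blowing up $V_1\times V_2$ gives a small resolution $\widetilde\Z\to\Z$, whose exceptional locus is a $\pp$-bundle $E\to D\times D$.
By descent, a class in $K_0(\widetilde\Z)$ comes from $KH_0(\Z)$ exactly when it dies in
\[
K_0(E)/K_0(D\times D)\cong K_0(D\times D).
\]
The strict transform of $V_1\times V_1$ is isomorphic to $V_1\times V_1$ and meets $E$ transversally in a section.
So if $K_0(V_1\times V_1)\to K_0(D\times D)$ is surjective, any extension of the diagonal class to $\widetilde\Z$ can be corrected by a class supported on the central fibre so that it descends.
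Theorem \ref{thm:KH} then applies.
\end{example}

\end{document}
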